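\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tn}[1]{\|#1\|_{\mathrm T}}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\Cyc}{Cyc}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}

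\begin{document}

\title{Chebyshev emulation by linear programs:\\
cyclic polytopes and nonnegative polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the standard cyclic polytope with $N$ vertices in dimension $d$ is a projection of a polyhedron with $(d\log N)^{O(1)}$ facets. The best earlier bound known to us is $O(\log N)^{\lfloor d/2\rfloor}$. Consequently, the cone of univariate nonnegative polynomials of degree $d$ and the cone of positive semidefinite Toeplitz matrices can be approximated to accuracy $\eps$ by linear programs of size polynomial in $d$ and $\log(1/\eps)$. For $d\ge4$ we prove lower bounds of order $\log^{2-o(1)}(1/\eps)$ for linear programs and $\log^{1-o(1)}(1/\eps)$ for second-order cone programs. This determines the optimal size up to a polynomial in both models. The construction resembles in one respect the Chebyshev emulation of polynomials by deep ReLU networks: the linear program carries a fixed family of Chebyshev features, and all emulation errors are controlled by sums of Chebyshev coefficients.
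\end{abstract}

\section{Introduction}
\label{sec:intro}

Ben-Tal and Nemirovski \cite{BN} showed that the second-order cone can be approximated to accuracy $\eps$ by a projection of a polyhedron whose size is polynomial in the dimension and in $\log(1/\eps)$. The cone of all positive semidefinite matrices has no such approximation \cite{BFPS,Fa21}.

This paper concerns the cone of nonnegative polynomials in one variable and its dual, the cone of positive semidefinite Toeplitz matrices. These cones underlie univariate polynomial optimization, moment problems and filter design. From degree four on they have no exact second-order cone representation \cite{Fa19,AHPSZ}, and exact semidefinite representations need blocks whose size grows with the degree \cite{Av}. Ahmadi, Hall, Papachristodoulou, Saunderson and Zheng \cite{AHPSZ} asked how many second-order cones are needed to approximate the cone of nonnegative univariate polynomials of degree $d\ge4$ to accuracy $\eps$.

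The discrete counterpart is the extension complexity of the standard cyclic polytope
\[
\Cyc_{d,N}:=\conv\{(x,x^2,\dots,x^d):x=0,1,\dots,N-1\}.
\]
Bogomolov, Fiorini, Maksimenko and Pashkovich \cite{BFMP} gave an extended formulation of size $O(\log N)^{\lfloor d/2\rfloor}$, while counting faces gives only the lower bound $\Omega(d\log(N/d))$ \cite{Go}. To our knowledge, it has remained open whether the exponent of $\log N$ must grow with $d$.

We answer both questions up to a polynomial. Our choice of the Chebyshev basis follows the emulation of polynomials by ReLU networks due to Opschoor and Schwab \cite{OS}, who do not consider linear programs.

\subsection{Layout}
Section~\ref{sec:contrib} states the results, explains the method and compares it with earlier work. Section~\ref{sec:prelim} collects facts on lifts and on Chebyshev coefficients. Section~\ref{sec:emul} contains the main construction, on a dyadic grid. In Section~\ref{sec:lifts} we deduce the upper bounds and prove the lower bounds. Section~\ref{sec:concl} discusses what remains open.

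\subsection{Notation}
The letters $C,c>0$ stand for absolute constants, which may change from line to line. We write $\log$ for the binary and $\ln$ for the natural logarithm. The space of real polynomials of degree at most $d$ is $\bbP_d$, the Chebyshev polynomials of the first kind are $T_l$, and $\|\cdot\|_\infty$ is the maximum norm on $[-1,1]$. The cone of positive semidefinite $2\times2$ matrices is $\bbS^2_+$. For a linear functional $L$ and a set $A$ we abbreviate $L(\one_A)$ by $L(A)$.

\section{Contributions}
\label{sec:contrib}

An \emph{LP lift of size $m$} of a convex set is a polyhedron, given by $m$ inequalities and any number of equations, that is mapped linearly onto the set. The least such $m$ is the \emph{extension complexity} $\xc$. An \emph{SOC lift of size $m$} of a cone is a section of $(\bbS^2_+)^m$ by a linear subspace that is mapped linearly onto the cone.

Let $\cP_d$ be the cone of all $q\in\bbP_d$ that are nonnegative on $[-1,1]$. We call a convex cone $\cC\subset\cP_d$ an \emph{$\eps$-approximation} of $\cP_d$ if
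\[
q+\eps\|q\|_\infty\in\cC\qquad\text{for all }q\in\cP_d.
\]

\subsection{Main results}

\begin{theorem}
\label{thm:cyclic}
For all $N>d\ge2$ we have $\xc(\Cyc_{d,N})\le(d\log N)^C$.
\end{theorem}

\begin{theorem}
\label{thm:cone}
Let $d\ge2$ and $0<\eps\le1/2$. There exist the following cones, each with an LP lift of size at most $(d\log(1/\eps))^C$:
\begin{enumerate}[(i)]
\item an $\eps$-approximation of $\cP_d$;
\item a cone $\cY$ of real Toeplitz matrices $Y=(y_{|i-j|})_{i,j=0}^d$ that contains all positive semidefinite ones, such that $Y+\eps y_0\,\mathrm{Id}\succeq0$ for all $Y\in\cY$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{thm:lower}
Let $d\ge4$, let $N>d$, and let $N$ and $1/\eps$ exceed a suitable absolute constant.
\begin{enumerate}[(i)]
\item We have $\xc(\Cyc_{d,N})\ge c\log^2N/(\log\log N)^3$.
\item Every LP lift of an $\eps$-approximation of $\cP_d$ has size at least $c\log^2(1/\eps)/(\log\log(1/\eps))^3$.
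\item Every SOC lift of an $\eps$-approximation of $\cP_d$ has size at least $c\log(1/\eps)/(\log\log(1/\eps))^3$.
\end{enumerate}
\end{theorem}

An $\eps$-approximation spans $\bbP_d$, so its SOC lifts also have size at least $(d+1)/3$. Linear inequalities are special second-order cone constraints. Hence, for $d\ge4$ and small $\eps$, the optimal size is $(d\log(1/\eps))^{\Theta(1)}$ in both models.

\subsection{Chebyshev-based LP emulation}
\label{sec:idea}

In \cite[Sections 2.2 and 4.2]{OS}, the hidden layers of a network emulate $T_1,\dots,T_d$ independently of the target polynomial. The target enters only through the output weights, which are its Chebyshev coefficients. The error is at most the sum of their absolute values times the error in the features. Products are handled by $2T_lT_{l'}=T_{l+l'}+T_{|l-l'|}$, and the good conditioning of the basis keeps all losses polynomial in $d$.

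Our linear programs use Chebyshev coefficients in a similar way. On a dyadic cell $I$ of height $k$, a polynomial $q$ is a linear combination of the features $T_l\circ\sigma_k$, where $\sigma_k$ is a sawtooth of period $2^k$. Its coefficient sum is bounded by an explicit quantity $V(I)$. The linear program has variables for these features, but it cannot afford the indicator functions of all cells. It therefore emulates $\one_I$ by the indicator of a larger set $W(I)$ from a small fixed family. The resulting error is at most $V(I)$ times the mass of a discrepancy set. We choose $W(I)$ so that this set only meets regions where $q$ is much larger than $V(I)$, and there the error can be absorbed.

The main difficulty is the choice of $W(I)$. A cluster of many zeros keeps $q$ small on an interval much longer than $I$, so $W(I)$ must avoid intervals of many different lengths. Lemma~\ref{lem:cover} shows that tests at $O(\log(d\log N))$ scales suffice, and that polynomially many sets of scales serve all $q$.

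Several further ingredients are borrowed. Resolving one binary scale at a time by folding or sawtooth maps goes back to \cite{BN,Yar}. Multiplying constraints by indicator functions is the method of Sherali and Adams \cite{SA}. Fingerprints modulo primes and Newman's sampling argument come from communication complexity \cite{KN}. Step~3 in the proof of Lemma~\ref{lem:cover} is a variant of Cartan's covering lemma \cite{Le}.

\subsection{Comparison with previous results}

The formulation in \cite{BFMP} factors each facet polynomial into quadratics and pays a factor $O(\log N)$ for each of them. It improves on the trivial bound $N$ only for $d=O(\log N/\log\log N)$. Theorem~\ref{thm:cyclic} makes the exponent independent of $d$ and is nontrivial up to $d=N^c$.

For $\cP_d$, a grid alone gives linear programs of size polynomial in $1/\eps$. A grid combined with \cite{BFMP} gives size $O(\log(d/\eps))^{\lfloor d/2\rfloor}$. Theorem~\ref{thm:cone} is polynomial in $d$ and $\log(1/\eps)$ simultaneously. Small \emph{semidefinite} lifts of trigonometric cyclic polytopes were found in \cite{FSP}.

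For fixed $d$, the previous lower bound on $\xc(\Cyc_{d,N})$ was of order $\log N$. Theorem~\ref{thm:lower} shows that the bound of \cite{BFMP} is optimal for $d=4,5$, up to powers of $\log\log N$.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Lifts and factorizations}
\label{sec:fact}

We use the following standard facts.
\begin{enumerate}[(F1)]
\item Suppose a convex set has an LP lift of size $m$. Then there are maps $\alpha,\beta$ with values in $\R_+^{m+1}$ such that $f(v)=\langle\alpha(f),\beta(v)\rangle$ for all points $v$ of the set and all affine functions $f$ that are nonnegative on it \cite{Ya}.
\item Suppose a cone has an SOC lift of size $m$. Then there are maps $A_r,B_r$ with values in $\bbS^2_+$ such that $f(v)=\sum_{r=1}^m\tr(A_r(v)B_r(f))$ for all $v$ in the cone and all $f$ in its dual \cite{GPT}.
\item For $0<\delta\le1/2$ there are maps $\alpha,\beta:\bbS^2_+\to\R_+^h$, with $h\le C\log(1/\delta)$, such that $\langle\alpha(A),\beta(B)\rangle=\tr(AB)+\delta\tr A\tr B$. This is (F1) applied to the polyhedral approximation of $\bbS^2_+$ in \cite{BN}.
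\end{enumerate}

\subsection{Sums of Chebyshev coefficients}

For $f=\sum_lf_lT_l$ put $\tn f:=\sum_l|f_l|$.

\begin{lemma}
\label{lem:cheb}
We have $\tn{fg}\le\tn f\tn g$. If $f\in\cP_d$, then $\|f'\|_\infty\le2d^3f_0$.
\end{lemma}

\begin{proof}
The product formula gives $\tn{T_lT_{l'}}=1$, which implies the first claim. For $l\ge1$ we have $f_l=\frac2\pi\int_0^\pi f(\cos\theta)\cos(l\theta)\,d\theta$. Hence $f\ge0$ implies $|f_l|\le2f_0$. Now use $\|T_l'\|_\infty=l^2$.
\end{proof}

\subsection{Dyadic cells and local features}
\label{sec:cells}

Let $X=\{0,\dots,2^n-1\}$ and $\iota_t(x):=\lfloor x/2^t\rfloor$ for $0\le t\le n$. A \emph{cell of height $t$} is a level set $I$ of $\iota_t$, and $\iota(I)$ denotes the value of $\iota_t$ on it. The cells form a binary tree with root $X$. If $I$ has height $k\le t$, then $I^t$ is the cell of height $t$ containing $I$. These cells, including $I$ itself, are the \emph{ancestors} of $I$. Define sawtooth functions $\sigma_t:X\to[-1,1]$ by
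\[
\sigma_0:=0,\qquad \sigma_t(x):=\frac{2\,(x\bmod2^t)}{2^t-1}-1\quad(t\ge1).
\]

Let $q(x)=\prod_{i=1}^p(x-z_i)$ with real $z_i$. For a cell $I$ of height $k$, with midpoint $c_I$ and radius $r=(2^k-1)/2$, put
\[
f_I(\xi):=q(c_I+r\xi),\qquad q_I:=f_I\circ\sigma_k,\qquad
V(I):=\prod_{i=1}^p\max_{x\in I}|x-z_i|=\prod_{i=1}^p(|c_I-z_i|+r).
\]
Thus $q_I$ is the $2^k$-periodic extension of $q|_I$, and $V$ is monotone under inclusion. Expanding $f_I=\prod_i((c_I-z_i)T_0+rT_1)$ and applying Lemma~\ref{lem:cheb} to each term gives
\begin{equation}
\label{eq:coef}
\tn{f_I}\le V(I),\qquad \tn{f_I-q(c_I)}\le V(I)-|q(c_I)|.
\end{equation}

\section{LP emulation of polynomials on a grid}
\label{sec:emul}

Throughout this section $d,n\ge2$. A polynomial $q(x)=\prod_{i=1}^p(x-z_i)$ is called \emph{admissible} if $1\le p\le d$, all $z_i$ belong to $X$, and $q\ge0$ on $X$.

\begin{proposition}
\label{prop:main}
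There is a set $\Phi$ of at most $(dn)^C$ nonnegative functions on $X$ whose conic hull contains the constant $1$ and every admissible polynomial.
\end{proposition}

The proof is given in Section~\ref{sec:proof}, after three lemmas. We fix
\[
K:=11d^2n,\qquad R:=12nK,\qquad s:=\lceil\log(20dR)\rceil,
\]
and let $\cM$ be the set of the first $nK^2$ primes. The numbers $K$, $R$, $2^s$ and $\max\cM$ are at most $(dn)^C$.

\subsection{The tree of a polynomial}

Let $q$ be admissible. A cell of height $t\ge1$ is \emph{split} if its distance to $\{z_1,\dots,z_p\}$ is less than $2d\,2^t$. The root is split, and so is the parent of any split cell. Let $\cD=\cD(q)$ consist of the root and the children of all split cells. Its cells that are not split are its \emph{leaves}. A prime $M$ \emph{separates} $\cD$ if distinct cells of $\cD$ of equal height have distinct indices modulo $M$.

\begin{lemma}
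\label{lem:tree}
\begin{enumerate}[(i)]
\item We have $|\cD|\le K$, and some $M\in\cM$ separates $\cD$.
\item If $I\in\cD$ has height $k<n$, then there is an $i$ with $|x-z_i|<6d\,2^k$ for all $x\in I$. If $k+s\le n$, then $V(I^{k+s})\ge RV(I)$.
\item For every leaf $I$ we have $\tn{f_I-q(c_I)}\le q(c_I)-V(I)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Each zero causes at most $4d+1$ cells of a given height to be split. Hence $|\cD|\le1+10d^2n$. There are fewer than $K^2$ pairs of cells in $\cD$, and a nonzero difference of indices has at most $n$ prime divisors.

(ii) The parent of $I$ is split, so some zero $z_i$ satisfies $|x-z_i|<(4d+2)2^k$ on $I$. The corresponding factor of $V(I^{k+s})$ is at least $2^{k+s-1}$, and the other factors do not decrease. So $V(I^{k+s})\ge2^sV(I)/(12d)\ge RV(I)$.

(iii) For a leaf of height $0$ we have $V(I)=q(c_I)$. For any other leaf, $q$ is positive on $\conv I$ and $|c_I-z_i|\ge4dr$ for all $i$. Thus $V(I)\le e^{1/4}q(c_I)\le\frac43q(c_I)$. In both cases the claim follows from \eqref{eq:coef}.
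\end{proof}

\subsection{Residue filters}

\begin{definition}
\label{def:filter}
A \emph{filter modulo $M$} is a sequence $Z=(Z_t)_{t=0}^n$ of subsets of $\Z/M\Z$. It \emph{accepts} a cell $F$ of height $t$ if $\iota(F)\bmod M\in Z_t$, and \emph{rejects} it otherwise.

Let $I\in\cD$ have height $k$. A cell $F\in\cD$ is \emph{low for $I$} if $V(F)<RV(I)$. The filter $Z$ \emph{protects} $I$ if
\begin{enumerate}[(a)]
\item $Z_t=\Z/M\Z$ for all $t<k+s$, and $Z$ accepts all ancestors of $I$;
\item every cell of height at least $k+s$ that is low for $I$ has a rejected ancestor.
\end{enumerate}
\end{definition}

We shall find protecting filters that are nontrivial only at a few heights. A set of heights $\Theta=\{t_0>t_1>\cdots\}$ is \emph{regular} if $t_0=n$, all gaps $t_i-t_{i+1}$ are powers of two, and adjacent gaps differ by a factor of at most two. There are at most $n3^{h+1}$ regular sets with at most $h$ elements.

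\begin{lemma}
\label{lem:cover}
Let $I\in\cD$ have height $k\le n-s$, and let $V(I)>0$. There are a regular set $\Theta\subset\{k+s,\dots,n\}$ with $|\Theta|\le C\log(dn)$ and a set $\cB\subset\cD$ with the following properties.
\begin{enumerate}[(i)]
\item Every cell of height at least $k+s$ that is low for $I$ has an ancestor in $\cB$.
\item For $B\in\cB$ let $\theta(B)$ be the number of $t\in\Theta$ for which $B^t$ is defined and $B^t\ne I^t$. Then $\theta(B)\ge1$ for all $B\in\cB$, and $\sum_{B\in\cB}8^{-\theta(B)}\le C\log(dn)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In Step 1 we measure the growth of $q$ around $I$. Step 2 defines $\Theta$, Step 3 defines $\cB$, and Step 4 verifies (ii).

\textbf{Step 1.}
Fix $x_0\in I$ and number the zeros so that $\delta_i:=|x_0-z_i|$ is nondecreasing. For $t\ge k$ put
\[
\mu_t:=\sum_{i=1}^p\frac{2^t}{\delta_i+2^t},\qquad
U_t:=\sum_{i=1}^p\ln\frac{\delta_i+2^t}{\delta_i+2^k}-\ln R,\qquad
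\Lambda_t:=1+\frac{U_t}{\mu_t}.
\]
The sequence $\mu_t$ is nondecreasing. Since $u/2\le\ln(1+u)\le u$ on $[0,1]$, we have
\[
\mu_t/2\le U_{t+1}-U_t\le\mu_t.
\]
By Lemma~\ref{lem:tree}(ii), $\delta_1<6d\,2^k$, so $U_{k+s}\ge\ln(2^s/(7dR))\ge1$. Also $U_{n+1}\le d(n+1)$.

For the rest of this step and in Step 2, $t$ ranges over $\{k+s,\dots,n\}$. The preceding inequalities give
\[
1\le\Lambda_t\le n+1,\qquad \Lambda_{t+1}\le\Lambda_t+1,\qquad
\frac1{\Lambda_t}\le\frac{\mu_t}{U_{t+1}}\le2\,\frac{U_{t+1}-U_t}{U_{t+1}}\le2\ln\frac{U_{t+1}}{U_t}.
\]
Summation yields
\begin{equation}
\label{eq:sumLambda}
\sum_t\frac1{\Lambda_t}\le2\ln(d(n+1)).
\end{equation}

Define $\ell_n:=\Lambda_n$ and $\ell_t:=\min\{\Lambda_t,\ell_{t+1}+1\}$ for $t<n$. Then $1\le\ell_t\le\Lambda_t$ and $|\ell_{t+1}-\ell_t|\le1$. Moreover, for $t<n$,
\[
\frac1{\ell_t}\le\frac2{\Lambda_t}+\ln\frac{\ell_t}{\ell_{t+1}}.
\]
Indeed, the logarithm is at least $1/\ell_t$ if $\ell_t=\ell_{t+1}+1$, and at least $-1/\Lambda_t$ if $\ell_t=\Lambda_t$. With \eqref{eq:sumLambda} we obtain
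\begin{equation}
\label{eq:sumell}
\sum_t\frac1{\ell_t}\le5\ln(d(n+1)).
\end{equation}

\textbf{Step 2.}
Let $t_0:=n$. As long as $t_i\ge k+s$, let $g_i$ be the largest power of two not exceeding $\max\{1,\ell_{t_i}/128\}$, and put $t_{i+1}:=t_i-g_i$. Let $\Theta$ be the set of those $t_i$ that are at least $k+s$.

From $t_i$ to $t_{i+1}$, the quantity $\max\{1,\ell_t/128\}$ changes by at most $g_i/128$. Hence $\Theta$ is regular. If $t_{i+1}\in\Theta$, then each of the $g_i$ heights in $(t_{i+1},t_i]$ satisfies $\ell_t\le257g_i$. These heights contribute at least $1/257$ to \eqref{eq:sumell}, so $|\Theta|\le C\log(dn)$.

For integers $g\ge1$ we also have
\begin{equation}
\label{eq:gap}
\ell_t\le127g\ \text{ and }\ t-g+1\ge k+s\quad\Longrightarrow\quad(t-g,t]\cap\Theta\ne\emptyset.
\end{equation}
This is clear if $t\in\Theta$. Otherwise $t_{i+1}<t<t_i$ for some $i$, so $g_i\ge2$ and $128g_i\le\ell_{t_i}\le\ell_t+g_i$. Then $g_i\le g$, and $t_{i+1}\in(t-g,t]$.

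\textbf{Step 3.}
Let $F$ be low for $I$ and of height $a\ge k+s$. By Lemma~\ref{lem:tree}(ii), $F$ is not an ancestor of $I$, so $x_0\notin F$. Let $y$ be the point of $F$ farthest from $x_0$, and define $b$ by $2^b\le|y-x_0|<2^{b+1}$. Then $a\le b<n$, and
\begin{equation}
\label{eq:differ}
F^t\ne I^t\qquad\text{for }a\le t\le b.
\end{equation}

If $\Lambda_b<32$, we put $F^b$ into $\cB$ and call it a cell \emph{of type $b$}. Here $b\in\Theta$ by \eqref{eq:gap} with $g=1$, so $\theta(F^b)\ge1$.

Now let $\Lambda_b\ge32$. Put $\rho_i:=\max_{x\in F}|x-z_i|$ and $\nu_t:=\#\{i:\rho_i<2^t\}$. As the $z_i$ are integers, $\rho_i\ge2^{a-1}$, so $\nu_t=0$ for $t<a$. Since $\prod_i\rho_i=V(F)<RV(I)\le R\prod_i(\delta_i+2^k)$, we have
\[
U_b<\sum_{i=1}^p\ln\frac{\delta_i+2^b}{\rho_i}.
\]
Write $u_i:=2^b/(\delta_i+2^b)$ and note that $\delta_i+2^b\le\rho_i+3\cdot2^b$. We distinguish two cases.
\begin{itemize}
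\item If $\rho_i\ge2^{b-1}$, then $\delta_i+2^b\le7\rho_i$, and the $i$-th term is at most $3\cdot2^b/\rho_i\le21u_i$.
\item If $\rho_i<2^{b-1}$, then $u_i\ge2/7$, and the $i$-th term is at most
\[
\ln7+\ln(2^{b-1}/\rho_i)\le21u_i+\#\{t\le b-1:\rho_i<2^t\}.
\]
\end{itemize}
It follows that
\begin{equation}
\label{eq:cartan}
U_b<21\mu_b+\sum_{t\le b-1}\nu_t,\qquad \nu_{b-1}\le\tfrac72\mu_b.
\end{equation}

Let $w:=\lfloor\Lambda_b/32\rfloor\ge1$ and $h_j:=b-2^jw$ for $j\ge0$. We claim that
\begin{equation}
\label{eq:heavy}
\nu_{h_j}>4^{-j}\mu_b\qquad\text{for some }j\ge0.
\end{equation}
Otherwise, since $\nu_t$ is nondecreasing, the sum in \eqref{eq:cartan} is at most
\[
\tfrac72w\mu_b+\sum_{j\ge0}2^jw\,4^{-j}\mu_b=\tfrac{11}2w\mu_b.
\]
Then $\Lambda_b<22+\frac{11}2w<32w\le\Lambda_b$, a contradiction.

Choose $j$ as in \eqref{eq:heavy}. Then $\nu_{h_j}>0$, so $h_j\ge a$. We put $F^{h_j}$ into $\cB$ and call it a cell \emph{of type $(b,j)$}. Consider the $j+1$ disjoint intervals
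\[
(h_0,b],\ (h_1,h_0],\ \dots,\ (h_j,h_{j-1}].
\]
If one of them has length $g$ and right endpoint $t$, then $g\ge w$ and $b-t\le g$. Hence $\ell_t\le\Lambda_b+g\le64w+g\le65g$. By \eqref{eq:gap} each interval meets $\Theta$, and \eqref{eq:differ} gives $\theta(F^{h_j})\ge j+1$.

Doing this for every $F$ defines $\cB$ and proves (i).

\textbf{Step 4.}
A cell of type $b$ has height $b$ and meets $\{y:2^b\le|y-x_0|<2^{b+1}\}$, so there are at most four of them. By \eqref{eq:sumLambda}, at most $C\log(dn)$ heights $b$ satisfy $\Lambda_b<32$. These cells therefore contribute at most $C\log(dn)$ to the sum in (ii).

Let $n_b:=\#\{i:2^{b-1}<\delta_i<2^{b+2}\}$. The zeros counted in \eqref{eq:heavy} satisfy $|y-z_i|<2^{h_j}\le2^{b-1}$, so they are among these $n_b$ zeros. A zero is at distance less than $2^{h_j}$ from at most three cells of height $h_j$. Hence there are at most $3\cdot4^jn_b/\mu_b$ cells of type $(b,j)$. Their total contribution is at most
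\[
\sum_b\frac{n_b}{\mu_b}\sum_{j\ge0}\frac{3\cdot4^j}{8^{j+1}}\le\sum_b\frac{n_b}{\mu_b}.
\]
Each index $i$ is counted in $n_b$ for at most three values of $b$. For these values $\mu_b\ge i/5$, because $\delta_1\le\dots\le\delta_i<2^{b+2}$. So the last sum is at most $15\sum_{i\le d}1/i\le C\log(dn)$.
\end{proof}

\begin{lemma}
\label{lem:family}
For each $M\in\cM$ there is a family $\cZ_M$ of at most $(dn)^C$ filters modulo $M$ with the following property. If $q$ is admissible and $M$ separates $\cD(q)$, then every $I\in\cD(q)$ is protected by a member of $\cZ_M$.
\end{lemma}

\begin{proof}
We include the filter that accepts everything. It protects $I$ if $k+s>n$ or $V(I)=0$.

For the remaining cells we use a random filter, whose distribution does not depend on $q$ or $I$. Choose $\Theta$ uniformly among the regular sets that obey the size bound of Lemma~\ref{lem:cover}. There are at most $(dn)^C$ of them. For $t\in\Theta$, put each residue into $Z_t$ independently with probability $1/8$. For $t\notin\Theta$, let $Z_t=\Z/M\Z$.

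Fix $q$ and $I$. With probability at least $(dn)^{-C}$ we choose the set $\Theta$ of Lemma~\ref{lem:cover}. Given this, all ancestors of $I$ are accepted with probability $8^{-|\Theta|}\ge(dn)^{-C}$. Condition on both events.

Because $M$ separates $\cD$, a cell $B\in\cB$ has a rejected ancestor with probability $1-8^{-\theta(B)}$. These events are decreasing in the remaining independent choices. By Harris' inequality \cite{Ha}, they all occur with probability at least
\[
\prod_{B\in\cB}\bigl(1-8^{-\theta(B)}\bigr)\ge\exp\Bigl(-2\sum_{B\in\cB}8^{-\theta(B)}\Bigr)\ge(dn)^{-C}.
\]
Thus the random filter protects $I$ with probability at least $\gamma:=(dn)^{-C}$.

Draw $\lceil(d+1)(n+1)/\gamma\rceil$ independent filters. A fixed pair $(q,I)$ is left unprotected with probability at most $e^{-(d+1)(n+1)}$. There are at most $2^{(d+1)(n+1)}$ pairs, so some outcome protects all of them.
\end{proof}

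\subsection{Emulation of admissible polynomials}
\label{sec:proof}

For a filter $Z$ modulo $M$, let $S(Z)$ be the set of $x\in X$ with $\iota_t(x)\bmod M\in Z_t$ for all $t$. Let $S_t(Z)$ be the set of $x$ for which $t$ is the least height at which this condition fails. These sets partition $X$.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Step 1 defines $\Phi$. Step 2 writes $q$ as a sum of positive terms and emulation errors. Step 3 locates the errors, and Step 4 absorbs them.

\textbf{Step 1.}
The \emph{basic sets} are the following subsets of $X$, for all $M\in\cM$ and $0\le t\le n$:
\begin{itemize}
\item the sets on which $\iota_t$ has a prescribed residue modulo $2^sM$, or modulo $2^{s+1}M$;
\item the sets $S(Z)$ and $S_t(Z)$ with $Z\in\cZ_M$.
\end{itemize}
An \emph{atom} is an intersection of at most seven sets, each of which is basic or the complement of a basic set. The empty intersection is $X$. We define
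\[
\Phi:=\{\one_A\cdot(1\pm T_l\circ\sigma_t):A\text{ an atom},\ 0\le l\le d,\ 0\le t\le n\}.
\]
These functions are nonnegative, there are at most $(dn)^C$ of them, and the constant $2$ is one of them.

Let $q$ be admissible, and let $L$ be a linear functional on $\R^X$ that is nonnegative on $\Phi$. By Farkas' lemma it suffices to show that $L(q)\ge0$. Splitting into atoms shows that $L$ preserves every pointwise inequality between functions that depend only on membership in seven given basic sets. It also shows that
\begin{equation}
\label{eq:error}
|L(\one_A\cdot f\circ\sigma_t)|\le\tn f\,L(A)\qquad(f\in\bbP_d)
\end{equation}
whenever $A$ is a Boolean combination of at most seven basic sets.

\textbf{Step 2.}
Choose $M\in\cM$ separating $\cD=\cD(q)$. For each $I\in\cD$ choose $Z^I\in\cZ_M$ protecting $I$. If $I$ has height $k$ and parent $P$, put
\begin{align*}
E(I)&:=\{x:\iota_k(x)\equiv\iota(I)\bmod2^sM\},&W(I)&:=E(I)\cap S(Z^I),\\
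E^+(I)&:=\{x:\iota_k(x)\equiv\iota(I)\bmod2^{s+1}M\},&W^+(I)&:=E^+(I)\cap S(Z^P).
\end{align*}
Let $G(I)$ be the symmetric difference of $W(I)$ and $W^+(I)$. For the root only $E$ and $W$ are defined, and both equal $X$.

For a split cell $P$, the set $E(P)$ is the disjoint union of the sets $E^+(I)$ over its two children $I$, and $q_P=q_I$ on $E^+(I)$. Hence $q_P\one_{W(P)}=\sum_Iq_I\one_{W^+(I)}$. Telescoping over the tree gives
\begin{equation}
\label{eq:telescope}
q=\sum_{I\text{ leaf}}q_I\one_{W(I)}+\sum_{I\in\cD\setminus\{X\}}q_I\bigl(\one_{W^+(I)}-\one_{W(I)}\bigr).
\end{equation}
Define the nonnegative numbers
\[
\Sigma_1:=\sum_{I\text{ leaf}}V(I)L(W(I)),\qquad
\Sigma_2:=\sum_{I\in\cD\setminus\{X\}}V(I)L(G(I)).
\]
Apply \eqref{eq:error} to \eqref{eq:telescope}. We use Lemma~\ref{lem:tree}(iii) for the first sum and \eqref{eq:coef} for the second, and obtain
\begin{equation}
\label{eq:Lq}
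L(q)\ge\tfrac12\Sigma_1-\Sigma_2.
\end{equation}

\textbf{Step 3.}
Let $I\in\cD$ have height $k$ and parent $P$. If $k+s>n$, then $E(I)=E^+(I)=I$, and $Z^I$ and $Z^P$ accept everything. In this case $G(I)=\emptyset$.

Assume now that $k+s\le n$. By Definition~\ref{def:filter}(a), $G(I)$ is the disjoint union of the following at most $3n$ \emph{pieces}, where $k+s\le t\le n$:
\begin{equation}
\label{eq:pieces}
W(I)\setminus E^+(I),\qquad
E^+(I)\cap S(Z^P)\cap S_t(Z^I),\qquad
E^+(I)\cap S(Z^I)\cap S_t(Z^P).
\end{equation}
Each piece $H$ involves three basic sets. It is contained in $E(I)$, and in $S(Z^I)$ or $S(Z^P)$. We claim:
\begin{equation}
\label{eq:block}
\text{every cell $F$ that is low for $I$ has an ancestor $F'$ with }H\cap E(F')=\emptyset.
\end{equation}
For $x\in E(I)$ write $\iota_k(x)=\iota(I)+2^sMu$ with $u\in\Z$. Then
\begin{equation}
\label{eq:carry}
\iota_{k+s}(x)=\iota(I^{k+s})+Mu,
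\end{equation}
and $x\in E^+(I)$ if and only if $u$ is even. There are three cases.

\emph{Case 1: $F\subset I^{k+s}$.} On the first piece in \eqref{eq:pieces}, $u$ is odd. By \eqref{eq:carry} this piece misses $E(I^{k+s})$. On any other piece, $Z^I$ or $Z^P$ rejects the residue of $\iota_t(x)$ for a fixed $t\ge k+s$. Both filters accept $I^t$, so the piece misses $E(I^t)$. The cells $I^{k+s}$ and $I^t$ are ancestors of $F$.

\emph{Case 2: $F$ has height at most $k+s$ and $F\not\subset I^{k+s}$.} The cells $F^{k+s}$ and $I^{k+s}$ have different indices modulo $M$. By \eqref{eq:carry}, $E(I)$ misses $E(F^{k+s})$.

\emph{Case 3: $F$ has height greater than $k+s$.} Since $V(I)\le V(P)$, the cell $F$ is also low for $P$. Thus Definition~\ref{def:filter}(b) applies to both $Z^I$ and $Z^P$. Let $Z$ be one of these filters with $H\subset S(Z)$, and let $F'$ be an ancestor of $F$ rejected by $Z$. Then $S(Z)$ misses $E(F')$.

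This proves \eqref{eq:block}.

\textbf{Step 4.}
Let $H$ be a nonempty piece of $G(I)$. Let $\cD_H$ be the set of cells of $\cD$ all of whose ancestors $F'$ satisfy $H\cap E(F')\ne\emptyset$. This is a subtree containing the root. By \eqref{eq:block},
\begin{equation}
\label{eq:high}
V(F)\ge RV(I)\qquad\text{for all }F\in\cD_H.
\end{equation}
Let $Q\in\cD_H$ be split. A child $F\notin\cD_H$ of $Q$ satisfies $H\cap W^+(F)\subset H\cap E(F)=\emptyset$. For any child $F$ we have
\[
\one_{H\cap W^+(F)}\le\one_{H\cap W(F)}+\one_{G(F)}.
\]
This inequality involves at most seven basic sets, so $L$ preserves it. Therefore
\[
L(H\cap W(Q))\le\sum_{F\in\cD_H\text{ child of }Q}\bigl(L(H\cap W(F))+L(G(F))\bigr).
\]
Iterate from the root, where $H\cap W(X)=H$, and use $L(H\cap W(F))\le L(W(F))$ at the leaves of $\cD$. This gives
\[
L(H)\le\sum_{F\in\cD_H\text{ leaf of }\cD}L(W(F))+\sum_{F\in\cD_H\setminus\{X\}}L(G(F)).
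\]
By \eqref{eq:high} we conclude that $V(I)L(H)\le(\Sigma_1+\Sigma_2)/R$. Summing over at most $K$ cells $I$ and $3n$ pieces for each of them,
\[
\Sigma_2\le\frac{3nK}R(\Sigma_1+\Sigma_2)=\tfrac14(\Sigma_1+\Sigma_2).
\]
Hence $\Sigma_2\le\Sigma_1/3$, and \eqref{eq:Lq} yields $L(q)\ge\Sigma_1/6\ge0$.
\end{proof}

\section{Lifts of cyclic polytopes and of polynomial cones}
\label{sec:lifts}

\subsection{Upper bounds}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
Let $\Gamma=\{0,\dots,N-1\}$, and let $\cN\subset\bbP_d$ be the cone of polynomials that are nonnegative on $\Gamma$. Its elements are the valid inequalities of $\Cyc_{d,N}$, so it is generated by the facet inequalities. By Gale's evenness condition \cite[Theorem 0.7]{Zi}, these are of the form
\[
x^\alpha(N-1-x)^\beta\prod_j(x-z_j)(x-z_j-1),\qquad\alpha,\beta\in\{0,1\},\quad z_j,z_j+1\in\Gamma.
\]
The product over $j$ is nonnegative at all integers. It is therefore equal to $1$ or admissible for $n=\lceil\log N\rceil$.

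Let $\Phi'$ consist of the restrictions to $\Gamma$ of the functions $x^\alpha(N-1-x)^\beta\varphi(x)$, with $\varphi\in\Phi$ from Proposition~\ref{prop:main}. These functions are nonnegative, and their conic hull contains $\cN$. Consequently,
\begin{align}
\cN&=\Bigl\{q\in\bbP_d:q|_\Gamma=\sum_{\varphi\in\Phi'}\lambda_\varphi\varphi\text{ for some }\lambda\ge0\Bigr\},\label{eq:liftN}\\
\cN^*&=\bigl\{L|_{\bbP_d}:L\in(\R^\Gamma)^*,\ L(\varphi)\ge0\text{ for all }\varphi\in\Phi'\bigr\}.\label{eq:liftdual}
\end{align}
For \eqref{eq:liftdual}, note that every such $L$ is nonnegative on $\cN$, and that $\cN^*$ is generated by the evaluations at points of $\Gamma$. Both lifts have size at most $4|\Phi|\le(d\log N)^C$. Adding the equation $L(1)=1$ to \eqref{eq:liftdual} gives a lift of $\Cyc_{d,N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Take $N=\lceil4d^3/\eps\rceil+1$, and identify $\Gamma$ affinely with the equispaced grid of $N$ points in $[-1,1]$. Its mesh width is $h\le\eps/(2d^3)$. The lifts \eqref{eq:liftN} and \eqref{eq:liftdual} have size at most $(d\log(1/\eps))^C$.

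Let $q=\sum_lq_lT_l\in\cN$ and $\eta:=\max\{0,-\min_{[-1,1]}q\}$. Lemma~\ref{lem:cheb}, applied to $q+\eta$, gives
\[
\eta\le\tfrac h2\|q'\|_\infty\le hd^3(q_0+\eta)\le\tfrac\eps2(q_0+\eta).
\]
Thus $\eta\le\eps q_0$, that is,
\begin{equation}
\label{eq:shift}
q+\eps q_0\in\cP_d\qquad\text{for all }q\in\cN.
\end{equation}

(i) The cone $\cC:=\{q+\eps q_0:q\in\cN\}$ is a linear image of $\cN$ and lies in $\cP_d$. It contains the positive constants. For $q\in\cP_d\subset\cN$ we have $q_0\le\|q\|_\infty$, so $q+\eps\|q\|_\infty\in\cC$.

(ii) Identify $y\in\R^{d+1}$ with the functional $q\mapsto\sum_ly_lq_l$. By the Carath\'eodory--Toeplitz theorem, $Y\succeq0$ if and only if $y_l=\int T_l\,d\mu$ for a finite positive measure $\mu$ on $[-1,1]$. Define
\[
\cY:=\{Y:((1+\eps)y_0,y_1,\dots,y_d)\in\cN^*\},
\]
which is a linear image of $\cN^*$. If $Y\succeq0$ and $q\in\cN$, then $\sum_ly_lq_l+\eps y_0q_0=\int(q+\eps q_0)\,d\mu\ge0$ by \eqref{eq:shift}. Hence $Y\in\cY$. Conversely, each element of $\cN^*$ is given by a positive measure on the grid. So $Y\in\cY$ implies $Y+\eps y_0\,\mathrm{Id}\succeq0$.
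\end{proof}

\subsection{Lower bounds}

The lower bounds use only the quartics $q_{a,a'}(x):=(x-a)^2(x-a')^2$ with $a,a'\in X=\{0,\dots,2^n-1\}$.

\begin{proposition}
\label{prop:lower}
Let $\beta_1,\dots,\beta_m$ be nonnegative functions on $X$. Suppose that for all $a,a'\in X$ there are $\alpha_r\ge0$ with
\[
q_{a,a'}\le\sum_{r=1}^m\alpha_r\beta_r\le q_{a,a'}+1\qquad\text{on }X.
\]
Then $m\ge cn^2/\log^3n$ for all sufficiently large $n$.
\end{proposition}

\begin{proof}
We may assume that $m\le n^2$ and $\max\beta_r=1$ for all $r$. Then always $\alpha_r\le2^{4n}$. Define the \emph{$r$-level} of $x$ as $\lfloor-\log\beta_r(x)\rfloor$ if $\beta_r(x)\ge2^{-5n}$, and as $\infty$ otherwise. There are at most $5n+2$ levels.

Put $g:=\lceil\log(4n)\rceil$ and $g':=g+2$. Let $t$ range over the multiples $0,g',2g',\dots$ with $t+g'\le n/2$. The \emph{$t$-neighbours} of $x$ are the $2^{g'}$ cells of height $t$ inside the cell of height $t+g'$ that contains $x$. A $t$-neighbour is \emph{remote} if its distance to $x$ is at least $2^{t+g}$. At least a quarter of the $t$-neighbours are remote. For a $t$-neighbour $H$ of $x$ let
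\[
J(x,H):=\{r:\text{the $r$-level of $x$ is finite and is not attained on }H\}.
\]
We estimate the mean of $|J(x,H)|$, for uniformly random $x$ and $H$, from both sides.

\textbf{Step 1.}
Let $H$ be remote, and let $x'\in X$ satisfy $D:=|x-x'|\ge2^{n/2}$. Pick $a\in H$ and consider $q=q_{a,x'}$. Then
\[
q(x)\ge4^{t+g}D^2,\qquad q(y)+1\le5\cdot4^tD^2\quad\text{for }y\in H\cup\{x'\}.
\]
Choose $r$ with $\alpha_r\beta_r(x)\ge q(x)/m$. Then $\beta_r(x)\ge2^{-5n}$. For $y\in H\cup\{x'\}$ we get $\beta_r(y)\le5m4^{-g}\beta_r(x)<\beta_r(x)/2$. Thus $r\in J(x,H)$, and $x$ and $x'$ have different $r$-levels.

Fix $t$ and put $u:=\lfloor n/(16\log n)\rfloor$. Call $x$ \emph{poor} if $|J(x,H)|\le u$ for some remote $t$-neighbour $H$. Label such an $x$ by one such set $J(x,H)$, together with its $r$-levels for $r\in J(x,H)$. There are at most $n^{4u}\le2^{n/4}$ labels. By the previous paragraph, points with the same label are at distance less than $2^{n/2}$. So at most half of the points are poor, and
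\begin{equation}
\label{eq:many}
\mathbb E\,|J(x,H)|\ge u/8\qquad\text{for each }t.
\end{equation}

\textbf{Step 2.}
Let $A\subset X$ have density $\omega>0$. For $x\in A$, let $\phi_t(x)$ be the fraction of its $t$-neighbours that meet $A$. Choose a cell of height $\max t+g'$ uniformly. If it meets $A$, descend by $g'$ heights at a time, always choosing uniformly among the subcells that meet $A$. This process reaches $x\in A$ with probability $2^{-n}\prod_t\phi_t(x)^{-1}$. These probabilities sum to at most one, so Jensen's inequality gives
\[
\frac1{|A|}\sum_{x\in A}\sum_t(1-\phi_t(x))\le\frac1{|A|}\sum_{x\in A}\ln\prod_t\phi_t(x)^{-1}\le\ln\frac1\omega.
\]
Equivalently, $\sum_t\Pr(x\in A,\ H\cap A=\emptyset)\le\omega\ln(1/\omega)$.

For fixed $r$, sum this over the sets $A$ of constant $r$-level. They partition $X$ into at most $5n+2$ parts, so the result is at most $\ln(5n+2)$. Summing over $r$ gives
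\[
\sum_t\mathbb E\,|J(x,H)|\le m\ln(5n+2).
\]
There are $\lfloor n/(2g')\rfloor$ values of $t$. Comparison with \eqref{eq:many} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(i) Each $q_{a,a'}$ is a valid inequality for $\Cyc_{d,N}$. Apply (F1) and Proposition~\ref{prop:lower} with $n=\lfloor\log N\rfloor$.

(ii) Let $\cC$ be an $\eps$-approximation, and let $n$ be maximal with $\eps2^{4n}\le1/2$. Identify $[0,2^n-1]$ affinely with $[-1,1]$. Since $\cC$ contains the positive constants, it contains all $q_{a,a'}+\frac12$. Evaluation at any $x\in X$ is nonnegative on $\cC$. So (F1) and Proposition~\ref{prop:lower} apply.

(iii) Keep the notation of (ii), and let $m\le n$ be the size of an SOC lift. By (F2),
\[
q_{a,a'}(x)+\tfrac12=\sum_{r=1}^m\tr\bigl(A_r(a,a')B_r(x)\bigr).
\]
Let $\bar B_r:=\sum_{x\in X}B_r(x)$. Replace $A_r$ by $\bar B_r^{1/2}A_r\bar B_r^{1/2}$ and $B_r$ by $\bar B_r^{-1/2}B_r\bar B_r^{-1/2}$, with the inverse taken on the range of $\bar B_r$. This preserves the identity and ensures that $\tr B_r(x)\le2$ and $\tr A_r\le2^{5n}$.

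Apply (F3) with $\delta=2^{-5n}/(4m)$ to each summand. The total error lies in $[0,\frac12]$, so we obtain at most $Cmn$ functions as in Proposition~\ref{prop:lower}. Therefore $m\ge cn/\log^3n$.
\end{proof}

\section{Conclusion and discussion}
\label{sec:concl}

Standard cyclic polytopes have extended formulations of size polynomial in $d$ and $\log N$. Nonnegative univariate polynomials and positive semidefinite Toeplitz matrices therefore admit polyhedral approximations of the kind that Ben-Tal and Nemirovski found for the second-order cone. In contrast to the case of the disc, size $O(\log(1/\eps))$ is not attainable by linear programs once $d\ge4$.

The results have three limitations. First, the exponent $C$ from our proof is very large, so the formulations are not meant for computation. For fixed $d\ge6$, the optimal exponent of $\log N$ lies between $2$ and $\min\{\lfloor d/2\rfloor,C\}$, and we do not know its value. Second, the filters in Lemma~\ref{lem:family} are chosen at random, and we have bounded only the number of inequalities. Third, Theorem~\ref{thm:cyclic} concerns the standard realization and cannot hold for the whole combinatorial type, since generic $N$-gons have extension complexity $\Omega(\sqrt N)$ \cite{FRT}.

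\end{document}
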